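# A Near-Optimal Algorithm for Dynamic Depth-First Search, and Related Lower Bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how to keep a depth-first forest of a changing graph with $n$ vertices and $m$ edges. For undirected graphs we give a deterministic algorithm that handles each insertion or deletion of an edge or a vertex in $O(n\log^4 n)$ worst-case time. The best earlier bound was $O(\sqrt{mn\log n})$, roughly $n^{3/2}$ on dense graphs. Since $\Omega(n)$ time per update is necessary, this settles the problem up to a polylogarithmic factor. The algorithm keeps overestimates of descendant sets and refreshes them on a hierarchy of scales. The total size of these sets bounds the cost of a search. For directed acyclic graphs we show that the known $O(mn)$ total time for insertions is optimal when $m=O(n)$, and that a polynomial improvement at any higher density would refute the online matrix–vector conjecture.

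## 1 Introduction

Many of the classical linear-time graph algorithms begin with a depth-first search [16]. We consider a dynamic version of this first step: a graph undergoes on-line updates, and after each one we must produce a depth-first forest of the current graph. Our main subject is undirected graphs under both insertions and deletions. We also treat two related problems, maintaining the blocks and bridges of such a graph and maintaining a depth-first tree of a directed acyclic graph.

Our conventions are as follows. Graphs are simple, and undirected except in Section 5. The vertex set $V$ is fixed and has $n>1$ elements. An **update at** a vertex $x$ inserts and deletes any number of edges incident to $x$. Edge updates are special cases. So are vertex insertions and deletions, if absent vertices are regarded as isolated. We let $m$, with $n\le m\le n^2$, be an upper bound on the number of edges present at any time. We write $\lg$ for the base-2 logarithm and put $\lambda=\lfloor\lg n\rfloor+1$. Every vertex of a rooted forest is its own ancestor and descendant. A **depth-first forest** is a rooted spanning forest in which every edge of the graph joins an ancestor and a descendant. To **maintain** one is to hold its parent pointers in an array after every update.

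Baswana, Chaudhury, Choudhary, and Khan [2] gave the first fully dynamic algorithm that beats recomputation. It takes $O(\sqrt{mn}\log^{2.5}n)$ worst-case time per update. They also gave an $\Omega(n)$ lower bound. Later work reduced the logarithmic factors and the space [4, 12]. The best bound we know of is the $O(\sqrt{mn\log n})$ of Baswana, Gupta, and Tulsyan [4]. These algorithms preprocess the graph in about $m$ time, recover a forest after $j$ updates in about $jn$ time, and start again when $j$ reaches about $\sqrt{m/n}$. The gap between $n$ and $\sqrt{mn}$ has been closed only for insertions, where $O(n)$ time per edge [7] and $O(n^2)$ total time [5] are known.

For directed acyclic graphs (**dags**), Franciosa, Gambosi, and Nanni [9] maintain a depth-first tree under $m$ insertions in $O(mn)$ total time. This bound, from 1997, is still the best known [11]. Baswana and Choudhary [3] handle deletions in $O(mn\log n)$ expected total time.

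Our approach resembles the dense-graph algorithm of Bender, Fineman, Gilbert, and Tarjan [6] for incremental cycle detection. Their searches could be guided by the size of each vertex, meaning its number of ancestors, but exact sizes are costly to maintain. They therefore keep one-sided estimates and correct them lazily on $\lg n$ scales. Scale $i$ acts once in every $\Theta(2^i)$ events, all scales cost the same, and a bound on the estimates bounds the searching.

We treat descendant sets similarly. We partition the graph into paths and give each path a list that overestimates the set of neighbors for which it is responsible. A path whose list has size about $n/2^i$ is refreshed about once in $2^i$ updates. Each scale adds only $O(n\log n)$ to the total size of the lists, and a search takes time nearly linear in this total. The new ingredient is a way to refresh the large lists while hardly disturbing the other paths: we search only the edges that touch the paths being refreshed.

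Several of our tools are borrowed. Walking to the farther end of a path goes back to Aggarwal and Anderson [1]. The search of Section 2 is essentially that of [2, 4], stated for a more general structure. Heavy paths are from [15]. Rebuilding in the background [14], along a chain of ever smaller batches [13], is a standard route to worst-case bounds.

Section 2 describes the search. Section 3 shows how to maintain the structure that it needs, and proves the main result. Section 4 gives some simple extensions. Section 5 proves the lower bounds for dags, and Section 6 lists what remains open.

## 2 A Search Algorithm for Covered Graphs

A **cover** of a graph $G$ consists of

- a partition of $V$ into paths of $G$, where $P(v)$ denotes the path containing $v$;
- a **list** $D(P)\subseteq V$ for each path $P$; and
- a set $E^*$ of edges of $G$, called **explicit**.

We require that for every edge $\{u,v\}$ of $G$,

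$$v\in D(P(u)),\qquad\text{or}\qquad u\in D(P(v)),\qquad\text{or}\qquad \{u,v\}\in E^*. \tag{1}$$

The **size** of a path $P$ is $|D(P)|$. The **weight** of the cover is $n+|E^*|+\sum_P|D(P)|$.

To represent a cover, we number the vertices from 1 to $n$ so that each path occupies consecutive numbers, in order. The **row** of $v$ is the $n$-bit string whose $j$th bit tells whether $v$ is adjacent to vertex number $j$.

We store each row in a balanced binary tree. Each leaf holds a single 1 or a nonempty run of 0s. Each node records the length of its substring and the number of 1s in it. A row with $d$ ones can be built from their sorted positions in $O(d+1)$ time. In $O(\log n)$ worst-case time we can extract a substring, catenate two strings, or change a bit. We also store the mirror image of every string, so reversal takes constant time. All operations use path copying [8], so they leave their arguments intact.

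A **probe** takes a vertex $v$ and a subpath of one of the paths. It returns the first and last neighbors of $v$ on the subpath, or reports that there are none. Using the row of $v$, a probe takes $O(\log n)$ time.

During the search, the unvisited vertices of each path $P$ form a subpath $\mathit{rest}(P)$, initially all of $P$. Each vertex $u$ has a set $A(u)$ of candidate children, initially its neighbors along explicit edges. We begin by inverting the lists, so that each $u$ knows the paths $Q$ with $u\in D(Q)$. Then, while some vertex $x$ is unvisited, we call Enter($x$, null). The two procedures are as follows.

**Enter**($x,p$)

1. Let $P=P(x)$. Let $S=[s_1,\dots,s_r]$ be the subpath of $\mathit{rest}(P)$ from $s_1=x$ to the end farther from $x$, breaking a tie arbitrarily.
2. Visit $s_1,\dots,s_r$ in order and remove them from $\mathit{rest}(P)$. Make $p$ the parent of $s_1$, and make $s_j$ the parent of $s_{j+1}$ for $j<r$.
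3. For each $v\in D(P)$ that has a neighbor on $S$, add $v$ to $A(s_j)$, where $j$ is the largest index of such a neighbor.
4. For $j=r$ down to 1, do Scan($s_j$).

**Scan**($u$)

1. For each $v\in A(u)$: if $v$ is unvisited, do Enter($v,u$).
2. For each $Q$ with $u\in D(Q)$: while $u$ has a neighbor $y$ in $\mathit{rest}(Q)$, do Enter($y,u$).

We call each subpath $S$ chosen by Enter a **segment**. A vertex $u$ **finishes** when Scan($u$) returns.

**Theorem 2.1.** *The search constructs a depth-first forest of $G$.*

*Proof.* Every vertex is visited once and is adjacent to its parent, if it has one. The visited but unfinished vertices always form a downward path from a root, and a newly visited vertex is appended to this path. Hence any vertex visited after $u$, but before $u$ finishes, is a descendant of $u$. It therefore suffices to show that every neighbor $v$ of $u$ has been visited when $u$ finishes.

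We use (1). If $\{u,v\}$ is explicit, then $v\in A(u)$, and line 1 of Scan($u$) examines $v$. If $u\in D(P(v))$, then line 2 of Scan($u$) leaves no neighbor of $u$ in $\mathit{rest}(P(v))$. Finally, suppose $v\in D(P(u))$, and let $u$ be $s_i$ on its segment. Enter adds $v$ to $A(s_j)$ for some $j\ge i$, and $s_j$ finishes no later than $u$. ∎

**Lemma 2.2.** *The search divides each path into at most $\lambda$ segments.*

*Proof.* A segment takes more than half of the vertices of $\mathit{rest}(P)$. ∎

**Theorem 2.3.** *On a cover of weight $W$, the search takes $O(W\log^2 n)$ time.*

*Proof.* By Lemma 2.2, line 3 of Enter makes at most $\lambda W$ probes in all. Thus the sets $A(u)$ have total size $O(\lambda W)$. Line 2 of Scan makes one unsuccessful probe for each pair $u,Q$ with $u\in D(Q)$. It makes at most $n$ successful probes, since each starts a segment. The remaining work is $O(\lambda W)$. ∎

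## 3 A Multiscale Algorithm for Undirected Graphs

By Theorem 2.3, it is enough to maintain a cover of weight $O(n\log^2 n)$ and to search it afresh after every update.

Two costs compete. Deleting an edge can break a path, and both pieces need the old list, so the weight can grow by $n$ per update. The heavy paths of a new depth-first forest would give a light cover again. But adopting them may break the vertex numbering into $\Omega(n)$ intervals, and each interval must be moved in all $n$ rows. We resolve this conflict by replacing only the paths of large size.

We start with the facts we need about heavy paths. Let $F$ be a rooted forest on $V$, and let $R\subseteq V$ contain all ancestors of its members. Each vertex of $R$ that has children in $R$ picks one of them with the most descendants, counting descendants in all of $F$. The picked edges partition $R$ into downward paths, the **heavy paths of $R$**. There is one for each leaf of $F[R]$. For a heavy path $Q$, let $\mathit{desc}(Q)$ be the set of descendants in $F$ of its top vertex.

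**Lemma 3.1.** *Each vertex is in at most $\lambda$ of the sets $\mathit{desc}(Q)$. For every $j\ge1$, at most $j$ of these sets have more than $n/j$ elements.*

*Proof.* If the top of a heavy path has a parent, then it has a sibling with at least as many descendants. The parent therefore has more than twice as many descendants. It follows that a vertex has at most $\lambda$ tops among its ancestors.

Call a vertex *big* if it has more than $n/j$ descendants. On each heavy path with a big top, take the lowest big vertex. Such a vertex has no big child in $R$, since otherwise its picked child would be big. As $R$ is closed under taking ancestors, it has no big proper descendant in $R$. So the vertices taken have disjoint subtrees, and there are at most $j$ of them. ∎

Call a cover **$k$-balanced** if, for every $j$ with $1\le j\le k$, at most $j$ paths have size greater than $n/j$. A $k$-balanced cover is also $k'$-balanced for every $k'\le k$.

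**Lemma 3.2.** *In $O(m\log n)$ time we can build a cover of $G$ that has weight at most $2n\lambda$ and is $k$-balanced for every $k$.*

*Proof.* Compute a depth-first forest by ordinary search. Take the heavy paths of $R=V$, with lists $D(Q)=\mathit{desc}(Q)$ and no explicit edges. Every edge joins an ancestor and a descendant, so (1) holds. Lemma 3.1 gives the weight and the balance. ∎

We now describe the central operation, a **refresh at scale $k$**. Its input is a $k$-balanced cover of a graph $G$ and a sequence of at most $4k$ updates that turns $G$ into $G'$. Its output is a cover of $G'$. The input cover is not destroyed.

Let $X$ be the set of vertices at which the updates occur. Call a path of the input cover **large** if its size exceeds $n/k$, and **small** otherwise. Let $U$ consist of $X$ and all vertices on large paths. Let $H$ be the spanning subgraph of $G'$ formed by the edges with at least one end in $U$.

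**Step 1 (change the rows).** Apply the updates to the rows, keeping the old numbering. Discard the explicit edges that have an end in $X$.

**Step 2 (search $H$).** Form a temporary cover of $H$. Its **active** paths are the single vertices of $X$ and the maximal subpaths of large paths that avoid $X$. Each active path gets the list $V$. Each vertex outside $U$ is a path by itself, with an empty list. There are no explicit edges. Search this cover, obtaining a depth-first forest $F$ of $H$.

**Step 3 (form new paths).** A **connector** is a vertex outside $U$ that has a child in $F$. Let $R$ consist of $U$ and the connectors. The **new paths** are the heavy paths $Q$ of $R$ in $F$, with lists $D(Q)=\mathit{desc}(Q)$.

**Step 4 (cut the small paths).** Remove the vertices of $R$ from the small paths. Each maximal subpath that remains is a **piece**, and it inherits the list of its old path. For each connector $c$, make explicit every edge of $G'$ that joins $c$ to a vertex on the list of its old path.

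**Step 5 (renumber).** Number the vertices of the new paths first, path by path, and then the other vertices in their old order. Permute every row to match. The output consists of the new paths, the pieces, their lists, and the explicit edges.

Step 2 is legitimate. The temporary cover satisfies (1), because every edge of $H$ has an end on an active path. Its paths occupy consecutive numbers. Moreover, the search probes only subpaths of active paths, and on these the rows of $G'$ give the correct answers for $H$. Step 3 is legitimate because $R$ contains every vertex that has a child, and so is closed under taking ancestors.

**Theorem 3.3.** *A refresh at scale $k$ produces a $k$-balanced cover of $G'$.*

*Proof.* The new paths partition $R$ and consist of edges of $H$. The pieces partition $V\setminus R$. They avoid $X$, so their edges are still present in $G'$. All explicit edges are edges of $G'$ as well.

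To check (1), consider an edge $\{u,v\}$ of $G'$. Suppose first that it has an end in $U$. Then it is an edge of $H$, so one end, say $u$, is a proper ancestor of the other in $F$. Hence $u\in R$, and $v$ is on the list of the new path containing $u$.

Now suppose that neither end is in $U$. Then the edge is also in $G$, and both ends were on small paths. If the edge was explicit, it remains so. If not, we may assume that $v$ was on the list of the old path of $u$. If $u$ is a connector, Step 4 makes the edge explicit. Otherwise $u$ is on a piece that has inherited this list.

Finally, let $1\le j\le k$. Every piece has size at most $n/k\le n/j$. By Lemma 3.1, at most $j$ new paths have size greater than $n/j$. ∎

The next lemma is the reason for searching $H$ instead of $G'$. A search of $G'$ could run through many small paths between two visits to $U$. In $H$, the vertices outside $U$ are pairwise nonadjacent.

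**Lemma 3.4.** *There are at most $9k\lambda$ connectors. The new vertex order is a catenation of $O(k\lambda)$ intervals of the old order, some of them reversed.*

*Proof.* There are at most $k$ large paths, and $|X|\le4k$. So there are at most $k+2|X|\le9k$ active paths. By Lemma 2.2, the search divides them into at most $9k\lambda$ segments, which we also call active.

A child of a connector is in $U$, since every edge of $H$ has an end in $U$. This child is the first vertex of an active segment, since every other vertex of an active segment has its parent in $U$. Distinct connectors have distinct children, so there are at most $9k\lambda$ connectors.

Thus $R$ is partitioned into at most $18k\lambda$ *parts*, the active segments and the single connectors. Each part is a downward path in $F$ and an interval of the old order. Every leaf of $F[R]$ is the last vertex of an active segment, so there are at most $9k\lambda$ new paths.

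If a new path meets a part, their intersection is a subpath of both, and it begins at the top of one of them. Hence there are at most $27k\lambda$ nonempty intersections. Each is an interval of the old order, and the new paths are catenations of them.

Lastly, $V\setminus R$ is obtained from the old order by removing the large paths, $X$, and the connectors. This leaves at most $1+5k+9k\lambda$ intervals. ∎

**Lemma 3.5.** *A refresh at scale $k$ increases the weight by at most $23n\lambda$. On a cover of weight $W$, it takes $O(W+kn\log^2n)$ time.*

*Proof.* The weight increases in three ways.

- The lists of the new paths have total size at most $n\lambda$, by Lemma 3.1.
- Step 4 removes at most $4k+9k\lambda\le13k\lambda$ vertices from small paths. Each removal creates at most one extra copy of a list of size at most $n/k$. The copies contribute at most $13n\lambda$.
- Each connector yields at most $n/k$ explicit edges. These contribute at most $9n\lambda$.

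For the time bound, Step 1 changes $O(kn)$ bits. The temporary cover has weight at most $(9k+1)n$, so Step 2 takes $O(kn\log^2n)$ time by Theorem 2.3. Steps 3 and 4 make $O(n\lambda)$ probes and otherwise take $O(W+n\lambda)$ time. By Lemma 3.4, Step 5 can assemble each of the $n$ rows with $O(k\lambda)$ extractions, reversals, and catenations. This takes $O(kn\log^2n)$ time in all. ∎

The increase in weight depends on neither $k$ nor $W$, so we can afford a chain of logarithmically many refreshes. We arrange them as follows.

Let $G_t$ be the graph after $t$ updates, and let $L=\lceil\lg(m/n)\rceil$. For each **level** $i$ with $0\le i\le L$, and each multiple $t$ of $2^i$, the algorithm builds a cover $C_i(t)$ of $G_t$. All the covers $C_i(0)$ are the same cover of $G_0$, built in advance by Lemma 3.2. For $t>0$ there are two cases.

- The cover $C_L(t)$ is built from scratch by Lemma 3.2. For this purpose level $L$ has its own copy of the graph, to which it first applies updates $t-2^L+1,\dots,t$.
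- For $i<L$, let $t'$ be the largest multiple of $2^{i+1}$ with $0\le t'\le t-2^{i+1}$, or let $t'=0$ if there is none. The cover $C_i(t)$ is obtained from $C_{i+1}(t')$ and updates $t'+1,\dots,t$ by a refresh at scale $2^i$.

The work of building $C_i(t)$ is spread evenly over the $2^i$ updates $t,\dots,t+2^i-1$. In particular, $C_0(t)$ is completed during update $t$. The algorithm ends that update by searching $C_0(t)$.

**Theorem 3.6.** *After $O(m\log n)$ preprocessing time, the algorithm deterministically maintains a depth-first forest in $O(n\log^4n)$ worst-case time per update.*

*Proof.* The cover $C_{i+1}(t')$ is ready when it is needed. Either $t'=0$, or it is completed by update $t'+2^{i+1}-1<t$. Also $t-t'<4\cdot2^i$, so the refresh is given few enough updates.

By downward induction on $i$, using Lemma 3.2, Theorem 3.3, and Lemma 3.5, each $C_i(t)$ is a $2^i$-balanced cover of $G_t$ of weight at most

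$$2n\lambda+23n\lambda(L-i)=O(n\log^2n).$$

For $i<L$, building $C_i(t)$ therefore takes $O(2^in\log^2n)$ time. Building $C_L(t)$ takes $O((2^Ln+m)\log n)=O(2^Ln\log n)$ time. Each level builds one cover at a time, so it does $O(n\log^2n)$ work per update. All levels together do $O(n\log^3n)$.

By Theorems 2.1 and 2.3, searching $C_0(t)$ gives a depth-first forest of $G_t$ in $O(n\log^4n)$ time. ∎

The algorithm can be run in $O(m\log^2n)$ space. Building $C_i(t)$ allocates $O(2^in\log^2n)$ words. Every cover derived from $C_i(t)$, directly or not, is a cover of some $G_s$ with $s<t+2^{i+2}$. Hence these words are not read after update $t+2^{i+3}$, and each level can reuse a constant number of regions of memory in rotation.

The time bound is optimal up to the factor $\log^4 n$. A linear lower bound appears in [2]. We include a short proof for completeness.

**Theorem 3.7.** *Any algorithm that maintains a depth-first forest with a prescribed root needs $\Omega(n)$ amortized time per edge update.*

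*Proof.* Take a root $r$ and a path on the other vertices, with ends $a$ and $b$. Alternate between having only the edge $\{r,a\}$ at $r$ and having only $\{r,b\}$. Each switch takes two updates and changes $n-1$ parents. ∎

## 4 Simple Extensions

The two extensions here leave the bound of Theorem 3.6 unchanged.

The first concerns roots. The covers do not depend on where the final search starts. We may therefore prescribe, anew at each update, the order in which vertices are tried as roots. We may also ask at any time for a depth-first tree from any vertex. It is returned, with its preorder and postorder, in $O(n\log^4n)$ time.

The second maintains the blocks, cut vertices, and bridges. Whenever Enter probes a vertex $v$ against a segment, we record the edges from $v$ to its first and last neighbors on the segment. Let $K$ consist of the forest edges, the explicit edges, and the recorded edges. It has $O(n\log^3n)$ edges.

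By (1), an edge not in $K$ has the form $\{v,s\}$, where $v$ was probed against the segment containing $s$. If $s$ is an ancestor of $v$, then the first neighbor of $v$ on that segment is a proper ancestor of $s$. If $s$ is a descendant of $v$, then the last neighbor is a proper descendant of $s$. In both cases a recorded edge closes a cycle of $K$ through $v$ and $s$.

So each omitted edge joins two vertices of a 2-connected block of $K$. It follows that $K$ has the same cut vertices, bridges, and vertex sets of blocks as the whole graph. We compute them by running the linear-time algorithm [16] on $K$.

## 5 Lower Bounds for Directed Graphs

In this section the graph is a dag with a fixed root from which every vertex is reachable. A **depth-first tree** is the tree of any depth-first search from the root. We use the following standard fact about searches of dags.

> (∗) From the time $v$ is visited until it finishes, only vertices reachable from $v$ are visited. When $v$ finishes, all of them have been visited.

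The difficulty in proving a lower bound is that the algorithm may choose any depth-first tree. In particular, it can protect one part of its tree by always searching that part first. We arrange that the route to either of two parts forces the way in which the other is entered. The simplest version of this idea gives an unconditional bound.

**Theorem 5.1.** *For every sufficiently large $n$, there is a sequence of $O(n)$ arc insertions, producing a dag with at most $n$ vertices and $O(n)$ arcs, on which every algorithm changes $\Omega(n^2)$ parent pointers.*

*Proof.* Let $\ell=\lfloor(n-5)/6\rfloor$. Build four directed paths $A_0,A_1,B_0,B_1$, each with positions $1,\dots,\ell+1$, and add arcs from the root to their first vertices. Add two sets $Y_A$ and $Y_B$ of $\ell$ sinks each. Add arcs from the ends of $A_0$ and $A_1$ to all of $Y_A$, and from the ends of $B_0$ and $B_1$ to all of $Y_B$.

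Say that a search has *state* $(a,b)$ if it visits the end of $A_a$ before that of $A_{1-a}$, and the end of $B_b$ before that of $B_{1-b}$. The end of $A_a$ is then the parent of all of $Y_A$, and the end of $B_b$ is the parent of all of $Y_B$. So a change of state changes at least $\ell$ parents.

In rounds $t=1,\dots,\ell$, let $(a,b)$ cycle through its four values. In round $t$ insert two arcs:

- from position $t$ of $A_a$ to position $t+1$ of $B_{1-b}$;
- from position $t$ of $B_b$ to position $t+1$ of $A_{1-a}$.

Positions increase along arcs, so the graph stays acyclic.

We claim that just after round $t$ no search has state $(a,b)$. Suppose one does. The first of the four ends that it visits is that of $A_a$ or $B_b$. By symmetry, assume it is that of $A_a$. No arc from another path enters $A_a$ after position $t$. Hence the vertex $p$ at position $t$ of $A_a$ is visited and unfinished at this moment. The only ends reachable from $p$ are those of $A_a$ and $B_{1-b}$. By (∗), the end of $B_{1-b}$ is visited before that of $B_b$, a contradiction.

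Thus the state changes at least once in every four rounds. This gives $\ell\lfloor\ell/4\rfloor$ parent changes. ∎

For denser graphs we nest this idea. Fix an integer $T\ge2$. We define a rooted dag $\Gamma_d$ with distinguished sinks $q(i,c)$, called **terminals**, where $0\le i<T^d$ and $c\in\{0,1\}^d$. The dag $\Gamma_0$ is a single vertex, which is both root and terminal. For $d\ge1$, the dag $\Gamma_d$ has vertices $h_0,\dots,h_{T-1}$, with root $h_0$. For each $s$ with $0\le s<T$ and each $a\in\{0,1\}$, it also has

- a copy $\Gamma(s,a)$ of $\Gamma_{d-1}$, whose terminal $q(i,c)$ is renamed $q(sT^{d-1}+i,\,ac)$;
- a path from $h_s$ through new vertices $p(s,a,s+1),\dots,p(s,a,T-1)$ to the root of this copy; and
- an arc from $p(s,a,t)$ to $h_t$ for each $t>s$.

The graph is acyclic: give $h_t$ the number $t$, give $p(s,a,t)$ the number $t-\frac12$, and put the copies last. Every vertex is reachable from the root and has out-degree at most two. The number of vertices satisfies $n_d=T^2+2Tn_{d-1}$. Hence $n_d+T\le2T(n_{d-1}+T)$, and $n_d\le(T+1)(2T)^d$.

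**Lemma 5.2.** *For every depth-first search of $\Gamma_d$ and every $i$, there is a string $c$ such that $q(i,c)$ is visited before all $q(j,c)$ with $j<i$.*

*Proof.* We use induction on $d$. The case $d=0$ is trivial. Otherwise let $t=\lfloor i/T^{d-1}\rfloor$. Each copy is entered only at its root and has no outgoing arcs. So it is searched without interruption, in depth-first order.

We first show that for some $b$, the copy $\Gamma(t,b)$ is searched before all $\Gamma(s,b)$ with $s<t$. Among the copies whose first index is at most $t$, let $\Gamma(s,a)$ be the first one entered. If $s=t$, take $b=a$.

If $s<t$, then $p=p(s,a,t)$ is visited and unfinished when $\Gamma(s,a)$ is entered, because every path to that copy contains $p$. The copies reachable from $p$ are exactly $\Gamma(s,a)$ and those with first index at least $t$. By (∗), $\Gamma(t,1-a)$ is searched before $p$ finishes. By (∗) and the choice of $\Gamma(s,a)$, no $\Gamma(s',1-a)$ with $s'<t$ is entered by then. So we can take $b=1-a$.

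Now apply the induction hypothesis to the search of $\Gamma(t,b)$ and the index $i-tT^{d-1}$, obtaining a string $c'$. Then $c=bc'$ has the required property. ∎

In the **online matrix–vector problem** (OMv), we are given an $N\times N$ Boolean matrix and then $N$ Boolean vectors. We must output each matrix–vector product before seeing the next vector. Henzinger, Krinninger, Nanongkai, and Saranurak [10] conjectured that this cannot be done in $O(N^{3-\delta})$ total time for any $\delta>0$.

**Theorem 5.3.** *Fix $0<\alpha\le1$ and $\epsilon>0$. Suppose that a depth-first tree of a dag with at most $n$ vertices and at most $n^{1+\alpha}$ arcs can be maintained under insertions in $O(n^{2+\alpha-\epsilon})$ total time, including preprocessing. Then OMv can be solved in $O(N^{3-\delta})$ time for some $\delta>0$. The same holds for deletions.*

*Proof.* Divide the columns of the matrix into $O(N^{1-\alpha})$ groups of at most $\lceil N^\alpha\rceil$ columns each. We treat each group with a separate graph and take the disjunction of the results. Let $M$ be the submatrix of one group.

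Let $d=\lceil\sqrt{\lg(N+1)}\,\rceil$ and $T=2^d$. Then $T^d>N$, $2^d=N^{o(1)}$, and $\Gamma_d$ has $N^{1+o(1)}$ vertices. For each $c\in\{0,1\}^d$, add to $\Gamma_d$ a graph $Z_c$. It has a vertex $x(c,j)$ for each column $j$ of $M$, a vertex $y(c,l)$ for each row $l$, and an arc from $x(c,j)$ to $y(c,l)$ whenever $M_{lj}=1$. Add arcs from $q(0,c)$ to all of $Z_c$, so that every vertex is reachable.

When the $i$th vector $v$ arrives, insert an arc from $q(i,c)$ to $x(c,j)$ for every $c$ and every column $j$ of $M$ with $v_j=1$. We claim that entry $l$ of the product is 1 if and only if, for some $c$, the grandparent of $y(c,l)$ in the maintained tree is $q(i,c)$.

If such a $c$ exists, the two tree arcs give a column $j$ with $v_j=M_{lj}=1$. Conversely, suppose there is such a column. No arc returns from any $Z_c$ to $\Gamma_d$, so the search that defines the tree induces a depth-first search of $\Gamma_d$. Take $c$ from Lemma 5.2. The only vertices outside $Z_c$ with arcs into it are among $q(0,c),\dots,q(i,c)$. So all of $Z_c$ is unvisited when $q(i,c)$ is visited. By (∗), $y(c,l)$ becomes a descendant of $q(i,c)$, and hence its grandchild. This proves the claim.

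For some $n=N^{1+o(1)}$, each graph has at most $n$ vertices and at most $n^{1+\alpha}$ arcs. Over all groups, maintaining the trees takes $N^{1-\alpha}\cdot N^{2+\alpha-\epsilon+o(1)}=N^{3-\epsilon+o(1)}$ time. Generating the arcs and reading the grandparents takes $N^{3-\alpha+o(1)}$ time.

For deletions, begin with arcs from every $q(i,c)$, $1\le i\le N$, to every $x(c,j)$. Assign the vectors the indices $i=N,N-1,\dots,1$. To process $v$ with index $i$, delete the arcs from $q(i,c)$ to $x(c,j)$ with $v_j=0$, for all $c$. Read the product as before. Then delete the remaining arcs out of the vertices $q(i,c)$. ∎

The updates in both theorems do not depend on the trees that the algorithm chooses. The bounds therefore also apply to randomized algorithms that assume an oblivious adversary, using the randomized form of the conjecture in Theorem 5.3.

## 6 Concluding Remarks

A depth-first forest of a fully dynamic undirected graph can be maintained in $O(n\log^4n)$ worst-case time per update, against a lower bound of $\Omega(n)$. We have not tried to minimize the logarithmic factors. Maintaining the covers costs only $O(n\log^3n)$ per update, so the final search is the first place to look for savings. We do not know whether $O(n)$ time is attainable, as it is for edge insertions alone.

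For dags, Theorem 5.1 shows that the bound of [9] is tight on sparse graphs. Theorem 5.3 shows that neither it nor the bound of [3] can be improved by a polynomial factor at higher densities, unless the OMv conjecture is false. This separates depth-first trees from topological orders, which can be maintained under insertions in $O(n^2\log n)$ total time [6]. For directed graphs with cycles our lower bounds still hold, but we know of no incremental algorithm polynomially faster than recomputation. Whether $O(mn)$ total time is possible there remains open.
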